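# Power quotients, Dehn fillings and a question of Nori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be an effective divisor with $D^2>0$ on a smooth complex projective surface $X$. In 1983, Nori asked whether the fundamental groups of the normalised components of $D$ normally generate a subgroup of finite index in $\pi_1(X)$. We give two negative answers. In the first, $D$ is ample with simple normal crossings, and all its components split completely in an infinite tower of finite étale covers, so the answer is also negative for the algebraic fundamental group. In the second, $D$ is an irreducible curve with $r$ nodes and $D^2>(2-\epsilon)r$, so the constant in Nori's weak Lefschetz theorem is optimal. The examples come from quotients of the mapping class group of the five-punctured sphere by powers of Dehn twists.

## 1 Introduction

### 1.1 Main results

Let $X$ be a smooth, connected, complex projective surface and $D$ an effective divisor on $X$. The normalisation $\tilde C$ of each irreducible component $C$ of $D$ determines a homomorphism $\pi_1(\tilde C)\to\pi_1(X)$, up to conjugacy. We write $N(D)$ for the normal subgroup generated by the images, and set
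$$\Pi(X,D)=\pi_1(X)/N(D).$$

Nori's weak Lefschetz theorem [Nor83] implies that, if $C$ is an irreducible nodal curve with $r$ nodes and $C^2>2r$, then the image of $\pi_1(\tilde C)$ has finite index in $\pi_1(X)$. In the same paper he asked whether positivity alone suffices, once the image is replaced by its normal closure.

**Nori's question.** *If $D^2>0$, is $\Pi(X,D)$ finite?*

Our first theorem shows that the failure of finiteness can be detected by finite covers.

**Theorem 1.1.** *For every prime $p$, there are a smooth complex projective surface $X$ and a reduced ample divisor $D\subset X$ with simple normal crossings such that $\Pi(X,D)$ has infinite pro-$p$ completion.*

In geometric terms, $X$ has an infinite tower of connected Galois étale covers, of $p$-power degree, each of which is trivial over every component of $D$. The examples are explicit: there is one for each power $n\geq 21$ of $p$.

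The divisors in Theorem 1.1 are reducible. Our second theorem treats the irreducible nodal curves of Nori's theorem.

**Theorem 1.2.** *Let $0<\epsilon<2$. There are a smooth complex projective surface $X$ and an irreducible nodal curve $C\subset X$, with $r$ nodes, such that:*

1. *$C^2>(2-\epsilon)r$, and in particular $C^2>0$;*
2. *$\Pi(X,C)$ maps onto a non-elementary hyperbolic group.*

Thus the constant $2$ cannot be lowered, even if one only asks for the normal closure to have finite index.

Earlier work on the question concentrated on linear representations, which give evidence for a positive answer. By work of Lasell–Ramachandran [LR96] and Zuo [Zuo96], complex linear representations of $\Pi(X,D)$ have finite image when $D$ is ample. In the other direction, Bogomolov–Katzarkov [BK98] proposed quotients of surface groups by powers of vanishing cycles as a source of counterexamples to the closely related Shafarevich conjecture. A counterexample to that conjecture was recently announced in [OAI26]. Its statement concerns the universal cover and involves no positivity, so it does not imply our theorems, and neither do they imply it. We know of no earlier negative answer to Nori's question over $\mathbb C$.

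Our setting is related to the work of Coulon–Sisto–Wilton [CSW25] on quotients of surface groups and mapping class groups by $n$th powers of simple loops and Dehn twists. They regard these groups as Dehn fillings, relate them through the Birman exact sequence, and use an auxiliary finite quotient to determine exactly what the filling does to each cyclic subgroup.

For the five-punctured sphere, the power quotient of the mapping class group is virtually the fundamental group of a projective surface, and curve stabilisers correspond to the components of an ample divisor. We take the filling one step further and kill deep finite-index subgroups of the curve stabilisers, as in the iterated fillings of [BHMS24]. A finite quotient then provides a cover in which the killed subgroups account for the *whole* fundamental groups of the components. Theorem 1.2 follows the same plan in a complex hyperbolic lattice commensurable with the power quotient for $n=5$.

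Theorem 1.1 has the following analytic consequence.

**Corollary 1.3.** *For $(X,D)$ as in Theorem 1.1, the infinite Galois cover of $X$ with group $\Pi(X,D)$ has no non-constant holomorphic functions.*

### 1.2 Questions

A positive answer to Nori's question would have settled the following special case. Our curves have normalisations of genus at least two, and we do not settle it.

**Question 1.4.** If $X$ contains a possibly singular rational curve of positive self-intersection, is $\pi_1(X)$ finite?

We also do not know whether the two theorems can be combined.

**Question 1.5.** Is there an irreducible curve $C\subset X$ with $C^2>0$ such that $\Pi(X,C)$ has infinite profinite completion?

### 1.3 Outline of the paper

Section 2 constructs the surfaces of Theorem 1.1 and computes $\Pi(X,D)$. Section 3 shows that this group is infinite, using the Birman sequence and the Golod–Shafarevich inequality.

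The last two sections prove Theorem 1.2 and are independent of Sections 2 and 3. In Section 4 we select a totally geodesic curve with many self-crossings in a ball quotient. In Section 5 we build a non-normal cover in which one lift of that curve has a deep fundamental group but retains enough crossings.

## 2 Power quotients and projective surfaces

### 2.1 The five-punctured sphere

Let $Y=\overline{\mathcal M}_{0,5}$ be the del Pezzo surface of degree five, and let $B=Y\setminus\mathcal M_{0,5}$. The divisor $B$ has simple normal crossings and consists of ten $(-1)$-curves, each meeting three others. It is linearly equivalent to $-2K_Y$, so it is ample.

The group $P=\pi_1(Y\setminus B)$ is the pure mapping class group of the five-punctured sphere. The components of $B$ correspond to the ten $P$-orbits of essential simple closed curves $c$. The Dehn twist $T_c$ is a meridian of the corresponding component $B_c$. The stabiliser $H_c\leq P$ of $c$ is the fundamental group of the complement of $B$ in a tubular neighbourhood of $B_c$. The local fundamental group at a node of $B$ is $\langle T_c,T_{c'}\rangle\cong\mathbb Z^2$, where $c$ and $c'$ are disjoint.

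We write $\mathrm{DT}^n$ for the subgroup of $P$ generated by all the elements $T_c^n$.

Forgetting a puncture gives the Birman exact sequence [FM12, Theorem 4.6]
$$1\to F_3\to P\to F_2\to 1. \tag{1}$$
Here $F_3$ is the fundamental group of the four-punctured sphere and $F_2$ is its pure mapping class group, in which every Dehn twist belongs to a free basis.

**Lemma 2.1.** *The group $P$ has a presentation with five generators and six relators, all of which lie in the commutator subgroup of the free group.*

*Proof.* The sequence (1) splits because $F_2$ is free. So $P$ has generators $x_1,x_2,x_3,y_1,y_2$ and six relations $y_jx_iy_j^{-1}=w_{ij}(x_1,x_2,x_3)$. Take the $x_i$ to be loops around punctures. Pure mapping classes preserve their conjugacy classes, so $w_{ij}$ is conjugate to $x_i$ in $F_3$. ∎

**Lemma 2.2.** *For every curve $c$, there is a homomorphism $P\to F_2\times\mathbb Z$ whose restriction to $H_c$ is an isomorphism. In particular, $H_c$ is a retract of $P$. If $c'\neq c$ is disjoint from $c$, then $T_c$ and $T_{c'}$ form part of a basis of $H_1(H_c;\mathbb Z)\cong\mathbb Z^3$.*

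*Proof.* The curve $c$ bounds a disc with two punctures. Forgetting one of them gives a map $P\to F_2$, whose restriction to $H_c$ is onto with kernel $\langle T_c\rangle$. It sends $T_{c'}$ to a Dehn twist, hence to a basis element.

Forgetting a puncture outside the disc instead sends $T_c$ to a basis element of $F_2$. So some homomorphism $P\to\mathbb Z$ sends $T_c$ to $1$. The product of the two maps has the required properties. ∎

### 2.2 A finite quotient

Fix a prime $p$ and a power $n$ of $p$. For a group $G$, let $I_G\subset\mathbb F_p[G]$ be the augmentation ideal, and let
$$G_{[n]}=\{g\in G: g-1\in I_G^n\}$$
be the $n$th Zassenhaus subgroup. We use four standard properties.

- Every homomorphism $G\to G'$ sends $G_{[n]}$ into $G'_{[n]}$.
- If $G$ is finitely generated, then $G/G_{[n]}$ is a finite $p$-group.
- The subgroup $G_{[n]}$ contains all $n$th powers, since $g^n-1=(g-1)^n$.
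- We have $(\mathbb Z^d)_{[n]}=n\mathbb Z^d$.

Together with Lemma 2.2, these give
$$H_c\cap P_{[n]}=(H_c)_{[n]},\qquad \langle T_c,T_{c'}\rangle\cap P_{[n]}=\langle T_c^n,T_{c'}^n\rangle \tag{2}$$
for all distinct disjoint curves $c,c'$.

Let $\pi:X_n\to Y$ be the normalisation of $Y$ in the finite cover of $Y\setminus B$ corresponding to $P_{[n]}$. Let $D_n$ be the reduced preimage of $B$. These are non-abelian versions of Hirzebruch's covers [Hir83].

**Proposition 2.3.** *The surface $X_n$ is smooth and projective, and $D_n$ is ample with simple normal crossings. Moreover,*
$$\pi_1(X_n)=P_{[n]}/\mathrm{DT}^n\qquad\text{and}\qquad \Pi(X_n,D_n)=P_{[n]}/K_n,$$
*where $K_n$ is the normal subgroup of $P$ generated by all the groups $(H_c)_{[n]}$.*

*Proof.* By (2), the map $\pi$ has the local form $(z,w)\mapsto(z^n,w)$ over a smooth point of $B$, and $(z,w)\mapsto(z^n,w^n)$ over a node. So $X_n$ is smooth and $D_n$ has normal crossings. The preimage of each component of $B$ is smooth, so the crossings are simple. Since $\pi$ is finite and $\pi^*B=nD_n$, the divisor $D_n$ is ample.

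The group $\pi_1(X_n)$ is obtained from $\pi_1(X_n\setminus D_n)=P_{[n]}$ by killing the meridians of $D_n$. These are exactly the elements $T_c^n$.

Let $C$ be a component of $D_n$ and $V$ a tubular neighbourhood of $C$. The map $\pi_1(V\setminus D_n)\to\pi_1(V)=\pi_1(C)$ is onto, and the image of $\pi_1(V\setminus D_n)$ in $P_{[n]}$ is $H_c\cap P_{[n]}$ for some curve $c$. Every curve $c$ arises in this way as the component and the base path vary. The formula for $\Pi(X_n,D_n)$ now follows from (2). ∎

## 3 Filling the curve stabilisers

In this section we show that $P/K_n$ has arbitrarily large finite $p$-quotients. We use the following form of the Golod–Shafarevich inequality [GS64, Vin65]; see also [Ers12].

**Theorem 3.1 (Golod–Shafarevich, Vinberg).** *Let $R$ be the algebra of non-commutative power series over $\mathbb F_p$ in $d$ variables, with maximal ideal $\mathfrak m$. Let $J$ be the closed two-sided ideal generated by elements $f_1,\dots,f_s$, where $f_i\in\mathfrak m^{d_i}$ and $d_i\geq 2$. If*
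$$1-dt+\sum_{i=1}^s t^{d_i}<0$$
*for some $t\in(0,1)$, then $R/J$ is infinite-dimensional.*

The presentation in Lemma 2.1 gives the polynomial $(1-3t)(1-2t)$, which is negative for $1/3<t<1/2$. A curve stabiliser has only about $2^n$ monomials of degree $n$, so in this range it costs very little to kill all of them. This way of making subgroups finite goes back to Golod [Gol64], and was developed by Ershov–Jaikin-Zapirain [EJ13].

**Proposition 3.2.** *If $n\geq 21$, then $P/K_n$ has finite $p$-quotients of arbitrarily large order.*

*Proof.* Take $d=5$. Map the free group on the generators of Lemma 2.1 to $R^\times$, sending the $i$th generator to $1+u_i$, where $u_i$ is the $i$th variable. Every word maps into $1+\mathfrak m$, and the six relators map into $1+\mathfrak m^2$.

Choose one curve $c$ in each of the ten orbits. By Lemma 2.2, there are words $a_c,b_c,z_c$ representing generators of $H_c$, with $z_c$ central in $H_c$. Let $J$ be the closed ideal generated by:

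- the six elements $\rho-1$, where $\rho$ is a relator;
- the elements $w(a_c-1,b_c-1)\,(z_c-1)^{n-j}$, where $c$ is one of the ten curves, $0\leq j\leq n$, and $w$ is a monomial of degree $j$ in two non-commuting variables.

The second family has fewer than $10\cdot 2^{n+1}$ members, all in $\mathfrak m^n$. For $t=7/20$ and $n\geq 21$,
$$1-5t+6t^2+10\cdot 2^{n+1}t^n=-0.015+20\,(0.7)^n<0,$$
because $(0.7)^{21}<0.0006$. By Theorem 3.1, the algebra $A=R/J$ is infinite-dimensional.

The first family of relations gives an algebra homomorphism $\theta:\mathbb F_p[P]\to A$. The right ideal $I_{H_c}^n$ of $\mathbb F_p[H_c]$ is generated by the monomials of degree $n$ in $a_c-1$, $b_c-1$ and $z_c-1$. Since $z_c$ is central in $H_c$, each of these is represented by a member of the second family. So $\theta$ sends $(H_c)_{[n]}$ to $1$ for each of the ten curves. Taking conjugates, it sends $K_n$ to $1$.

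The image of $P$ in the finite algebra $A_i=R/(J+\mathfrak m^i)$ is therefore a quotient of $P/K_n$. It is a $p$-group, because it lies in the image of $1+\mathfrak m$. It also spans $A_i$, so its order is at least $\dim A_i$, which tends to infinity. ∎

*Proof of Theorem 1.1.* Take $(X,D)=(X_n,D_n)$, where $n\geq 21$ is a power of $p$. By Proposition 2.3, the group $\Pi(X,D)$ has finite index in $P/K_n$. Its images in the finite $p$-groups of Proposition 3.2 therefore have unbounded order. ∎

**Remark 3.3.** Some $H_c$ maps onto the quotient $F_2$ in (1), and $H_c$ has finite image in $P/K_n$. So the image of $F_3$ has finite index in $P/K_n$. Up to finite index, $\Pi(X_n,D_n)$ is thus a quotient of a punctured surface group in which the $n$th power of every simple loop dies, as in [CSW25].

*Proof of Corollary 1.3.* Let $\hat X\to X$ be the cover and $\hat D=\sum_i\hat D_i$ the preimage of $D$. Each component $\hat D_i$ is compact, by the definition of $\Pi(X,D)$. Since $D$ is ample, it is connected and $\pi_1(D)\to\pi_1(X)$ is onto, so $\hat D$ is connected. Any holomorphic function $f$ on $\hat X$ is therefore constant on $\hat D$, and we may assume that it vanishes there.

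Suppose that $f\neq0$. Write $\operatorname{div}f=\sum_i m_i\hat D_i+Z$, where $m_i\geq1$ and $Z$ is effective and contains no $\hat D_i$. Choose $i$ with $m_i$ minimal. Distinct curves meet non-negatively, so
$$0=\operatorname{div}f\cdot\hat D_i\geq m_i\,(\hat D\cdot\hat D_i)>0,$$
a contradiction. ∎

## 4 Geodesic curves in a ball quotient

We now turn to Theorem 1.2. This section collects what we need about one arithmetic surface and its totally geodesic curves.

### 4.1 The lattice

Let $E=\mathbb Q(e^{2\pi i/5})$, with ring of integers $\mathcal O$. Consider the Hermitian form
$$h(z,w)=z_1\bar w_1+z_2\bar w_2-\tfrac{\sqrt5-1}{2}\,z_3\bar w_3 .$$
It has signature $(2,1)$, and it is definite at the other infinite place of $\mathbb Q(\sqrt5)$. So $\mathrm{SU}(h,\mathcal O)$ acts properly and cocompactly on the ball $\mathbb B$ of negative lines in $\mathbb C^3$. This lattice is commensurable with $P/\mathrm{DT}^5$ [YY84], although the proof will not use that fact.

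Let $\Gamma$ be its principal congruence subgroup of level $3$. If a root of unity $\lambda$ is an eigenvalue of an element of $\Gamma$, then $(\lambda-1)/3$ is an algebraic integer all of whose conjugates have modulus less than one, so $\lambda=1$. In particular, $\Gamma$ is torsion-free. Thus $X_0=\Gamma\backslash\mathbb B$ is a smooth projective surface with hyperbolic fundamental group $\Gamma$.

A vector $e\in\mathcal O^3$ with $h(e,e)>0$ defines a complex geodesic $\ell_e\subset\mathbb B$, consisting of the negative lines orthogonal to $e$. Let $H_e$ be its stabiliser in $\Gamma$.

An element of $H_e$ multiplies $e$ by some $\lambda\in\mathcal O$ with $\lambda\bar\lambda=1$. All conjugates of $\lambda$ have modulus one, so $\lambda$ is a root of unity, and hence $\lambda=1$. Therefore $H_e=\Gamma\cap\mathrm{SU}(e^\perp)$. This is an arithmetic group acting cocompactly on $\ell_e$.

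The map $H_e\backslash\ell_e\to X_0$ is an immersion, and it is the normalisation of its image $C_e$. We call $C_e$ a *geodesic curve*. There are infinitely many geodesic curves, because the union of the $\ell_e$ is dense in $\mathbb B$.

### 4.2 Choosing a curve

Let $C$ be an irreducible totally geodesic complex curve in $X_0$, or in a finite étale cover of $X_0$. Distinct complex geodesics meet in at most one point, and do so transversally. So at each point $x$, the curve $C$ consists of some number $m_x$ of smooth, pairwise transverse branches. Set
$$a(C)=g(\tilde C)-1,\qquad b(C)=\sum_x m_x(m_x-1),\qquad m(C)=\max_x m_x .$$
The normal bundle of the immersion of $\tilde C$ has degree $-a(C)$, by Hirzebruch proportionality. Hence
$$C^2=b(C)-a(C). \tag{3}$$

We use the following consequence of Ratner's theory, due to Möller–Toledo [MT15] and Koziarz–Maubon [KM]. Let $\omega$ be the Kähler form of $X_0$.

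**Theorem 4.1 (Equidistribution).** *There is a constant $\kappa>0$ with the following property. If $C_j\subset X_0$ are pairwise distinct geodesic curves, with areas $v_j$, then for every smooth $2$-form $\alpha$,*
$$\frac1{v_j}\int_{C_j}\alpha\longrightarrow\kappa\int_{X_0}\alpha\wedge\omega .$$

**Lemma 4.2.** *For every $\eta>0$, there are a geodesic curve $C\subset X_0$ and a positive integer $k$ such that*
$$m(C)\leq\eta k\qquad\text{and}\qquad k\,a(C)\leq\eta\, b(C).$$

*Proof.* Take a sequence $C_j$ of distinct geodesic curves. We first show that $m(C_j)/v_j\to0$ along a subsequence.

Let $x_j$ be a point of maximal multiplicity on $C_j$, and pass to a subsequence on which $x_j$ converges to a point $x$. Fix a small $\rho>0$. For large $j$, each branch through $x_j$ contributes area at least $\pi\rho^2$ to the ball $B(x,2\rho)$. Let $\phi:X_0\to[0,1]$ be smooth, equal to $1$ on that ball, and supported in $B(x,3\rho)$. Applying Theorem 4.1 to $\phi\omega$ gives
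$$\limsup_j\ \pi\rho^2\,m(C_j)/v_j=O(\rho^4).$$
Letting $\rho\to0$ proves the claim. Since $m(C_j)\geq1$, it also follows that $v_j\to\infty$.

By Theorem 4.1, the cohomology classes $[C_j]/v_j$ converge to $\kappa[\omega]$. So $C_j^2/v_j^2$ has a positive limit. By Gauss–Bonnet, $a(C_j)$ is a fixed multiple of $v_j$. Equation (3) then shows that $b(C_j)/v_j^2$ has a positive limit.

Set $k_j=\lceil m(C_j)/\eta\rceil$. Then $k_j/v_j\to0$, so $k_j\,a(C_j)/b(C_j)\to0$. Any sufficiently large $j$ gives the required pair. ∎

### 4.3 Dehn filling

We need the following case of the Dehn filling theorem of Osin [Osi07] and Groves–Manning [GM08].

**Theorem 4.3 (Dehn filling).** *Let $G$ be a torsion-free, non-elementary hyperbolic group, and let $H$ be a malnormal quasi-convex subgroup of infinite index. There is a finite set $\Phi\subset H\setminus\{1\}$ such that, for every finite-index normal subgroup $L\trianglelefteq H$ disjoint from $\Phi$, the group $G/\langle\!\langle L\rangle\!\rangle$ is non-elementary hyperbolic.*

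**Lemma 4.4.** *Each $H_e$ is a malnormal quasi-convex subgroup of infinite index in $\Gamma$.*

*Proof.* The group $H_e$ acts cocompactly on the convex set $\ell_e$, whose boundary is a proper subset of $\partial\mathbb B$. So it is quasi-convex and of infinite index.

A non-trivial element of $H_e\cap\gamma H_e\gamma^{-1}$ is loxodromic, and its axis lies in both $\ell_e$ and $\gamma\ell_e$. These two complex geodesics must then coincide, so $\gamma\in H_e$. ∎

## 5 Lifting a geodesic curve

Throughout this section, fix a geodesic curve $C=C_e$ and a positive integer $k$. Write $\ell=\ell_e$ and $H=H_e$.

To apply Theorem 4.3, we need a lift of $C$ whose fundamental group is deep in $H$. In a large principal congruence cover, a single lift accounts for too little of the preimage of $C$ to have positive self-intersection. We therefore use an intermediate cover, in which one lift accounts for a proportion close to $1/k$.

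### 5.1 A finite permutation representation

Let $q\equiv1\pmod{5k}$ be a large prime, and let $\mathfrak q$ be a prime of $\mathcal O$ above $q$, so that $\mathcal O/\mathfrak q=\mathbb F_q$. All asymptotic notation below refers to $q\to\infty$, with $C$ and $k$ fixed.

Let $f$ be the linear form $h(\cdot,e)$. We keep the symbols $e$ and $f$ for their reductions modulo $\mathfrak q$. For large $q$ we have $f(e)\neq0$, so
$$\mathbb F_q^3=\mathbb F_qe\oplus W,\qquad W=\ker f.$$

The groups $\mathrm{SU}(h)$ and $\mathrm{SU}(e^\perp)$ are simply connected, absolutely almost simple, and non-compact at one real place. Also, $q$ splits completely in $E$. Strong approximation [PR94, Theorem 7.12] therefore shows that, for large $q$, reduction modulo $\mathfrak q$ gives surjections
$$\Gamma\to\mathrm{SL}_3(\mathbb F_q)\qquad\text{and}\qquad H\to\mathrm{SL}(W),$$
where $\mathrm{SL}(W)$ fixes $e$. Let $L_q$ be the kernel of the second map.

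Let $U\leq\mathbb F_q^\times$ be the subgroup of $k$th powers, which has index $k$. Let $\Xi$ be the set of pairs $(Uv,V)$, where $V\subset\mathbb F_q^3$ is a two-dimensional subspace and $v\in V\setminus\{0\}$. The group $\Gamma$ acts transitively on $\Xi$, and
$$d:=|\Xi|=k(q+1)(q^2+q+1).$$
Define
$$\Omega=\{(Uv,V)\in\Xi:\ f(v)\in U,\ e\notin V\}.$$

**Lemma 5.1.** *The group $\mathrm{SL}(W)$ acts simply transitively on $\Omega$. In particular, $|\Omega|/d\to1/k$.*

*Proof.* A point of $\Omega$ has a unique representative with $f(v)=1$. Write $v=e/f(e)+w$ with $w\in W$. Then $V$ is spanned by $v$ and the line $V\cap W$, and the condition $e\notin V$ says that $w\notin V\cap W$.

This identifies $\Omega$, equivariantly, with the set of pairs consisting of a line in $W$ and a vector of $W$ outside that line. The group $\mathrm{SL}(W)$ acts simply transitively on such pairs. Hence $|\Omega|=q(q^2-1)$. ∎

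Choose $\xi_0\in\Omega$, and let $\Gamma'$ be its stabiliser in $\Gamma$. Let $X'=\Gamma'\backslash\mathbb B$, an étale cover of $X_0$ of degree $d$. Let $C'\subset X'$ be the image of $\ell$, which is an irreducible curve. By Lemma 5.1, we have $H\cap\Gamma'=L_q$. So the normalisation of $C'$ is $L_q\backslash\ell$.

**Proposition 5.2.** *For large $q$, the group $\Pi(X',C')$ maps onto a non-elementary hyperbolic group.*

*Proof.* Any given non-trivial element of $H$ lies outside $L_q$ for large $q$. Let $K$ be the normal closure of $L_q$ in $\Gamma$. By Theorem 4.3 and Lemma 4.4, the group $\Gamma/K$ is non-elementary hyperbolic for large $q$.

The subgroup $N(C')$ is the normal closure of $L_q$ in $\Gamma'$, so it is contained in $K$. Thus $\Pi(X',C')$ maps onto the image of $\Gamma'$ in $\Gamma/K$. That image has finite index, so it is non-elementary hyperbolic. ∎

### 5.2 Counting branches

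The next lemma says that up to three branches of $C$ at a point lift to $C'$ almost independently.

**Lemma 5.3.** *Fix $s\leq3$ distinct branches of $C$ at a point $x$. The number of points of $X'$ above $x$ at which all of them lift to branches of $C'$ is $(k^{-s}+o(1))\,d$.*

*Proof.* Choose a lift $\tilde x\in\mathbb B$ of $x$. The branches correspond to distinct complex geodesics $\gamma_1\ell,\dots,\gamma_s\ell$ through $\tilde x$, with $\gamma_i\in\Gamma$.

Identify the fibre above $x$ with $\Xi$, by sending $\Gamma'\gamma\tilde x$ to $\xi=\gamma^{-1}\xi_0$. At this point of the fibre, the $i$th branch lifts to $C'$ exactly when $\gamma\gamma_i\in\Gamma'H$. Since $H\xi_0=\Omega$, this is equivalent to $\xi\in\gamma_i\Omega$. Writing $\xi=(Uv,V)$ and $f_i=f\circ\gamma_i^{-1}$, the condition becomes
$$f_i(v)\in U\qquad\text{and}\qquad\gamma_ie\notin V.$$

The second requirement fails on a proportion $O(1/q)$ of $\Xi$. If $\xi$ is uniformly distributed, then so is the class $Uv$. It therefore suffices to show that the proportion of vectors $v\in\mathbb F_q^3$ with $f_i(v)\in U$ for all $i$ tends to $k^{-s}$.

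The forms $f_i$ are pairwise non-proportional over $E$, because the geodesics are distinct. They remain so modulo $\mathfrak q$ for large $q$. If $s\leq2$, they are linearly independent, and the proportion is exactly $(|U|/q)^s$.

Suppose that $s=3$. Over $\mathbb C$, all three forms vanish on the line $\tilde x$, so their determinant is zero. Hence $f_3=\alpha f_1+\beta f_2$ modulo $\mathfrak q$, with $\alpha\beta\neq0$.

The indicator function of $U$ is $k^{-1}\sum_{\chi^k=1}\chi$, where all multiplicative characters are extended by $\chi(0)=0$. For three such characters, the substitution $f_1(v)=y$, $f_2(v)=yt$ gives
$$\sum_{v\in\mathbb F_q^3}\prod_{i=1}^3\chi_i(f_i(v))
=q\,\Big(\sum_{y\neq0}\chi_1\chi_2\chi_3(y)\Big)\Big(\sum_t\chi_2(t)\chi_3(\alpha+\beta t)\Big).$$
There are three cases.

- If $\chi_2$ or $\chi_3$ is non-trivial, then the last factor is a Jacobi sum up to a root of unity, and has modulus at most $\sqrt q$.
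- If only $\chi_1$ is non-trivial, then the middle factor vanishes.
- If all three characters are trivial, then the product is $q(q-1)(q-2)$.

The required proportion is therefore $k^{-3}+O(q^{-1/2})$. ∎

Write $m'_y$ for the multiplicity of $C'$ at a point $y$, and set
$$\tau(C')=\sum_y m'_y(m'_y-1)(m'_y-2).$$

**Proposition 5.4.** *As $q\to\infty$,*
$$a(C')=(1+o(1))\frac{d\,a(C)}{k},\qquad b(C')=(1+o(1))\frac{d\,b(C)}{k^2},$$
*and*
$$\tau(C')\leq(1+o(1))\frac{d\,m(C)\,b(C)}{k^3}.$$

*Proof.* The map of normalisations $\tilde C'\to\tilde C$ is étale of degree $|\Omega|$. So Lemma 5.1 gives the first formula.

The numbers $b(C')$ and $\tau(C')$ count ordered pairs and ordered triples of distinct concurrent branches of $C'$. Each of these lies above a pair or triple of the same kind for $C$. The curve $C$ has $b(C)$ such pairs and at most $m(C)\,b(C)$ such triples. Summing Lemma 5.3 over these finite sets gives the other two estimates. ∎

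### 5.3 A nodal curve

It remains to remove the points of multiplicity at least three.

*Proof of Theorem 1.2.* Choose $0<\eta<\epsilon/10$, and let $C$ and $k$ be given by Lemma 4.2. Note that $b(C)>0$, because $a(C)>0$. By Propositions 5.2 and 5.4, we can choose $q$ so large that $\Pi(X',C')$ maps onto a non-elementary hyperbolic group and
$$b(C')>0,\qquad a(C')\leq2\eta\,b(C'),\qquad\tau(C')\leq2\eta\,b(C').$$

Let $X$ be the blow-up of $X'$ at all points $y$ with $m'_y\geq3$, and let $C''$ be the strict transform of $C'$. The branches of $C'$ are smooth and pairwise transverse, so one blow-up separates them. Thus $C''$ is an irreducible nodal curve, and its number $r$ of nodes satisfies $2r\leq b(C')$.

For every integer $m\geq3$, we have $m^2\leq\frac32m(m-1)(m-2)$. Using (3), we obtain
$$(C'')^2=b(C')-a(C')-\sum_{m'_y\geq3}(m'_y)^2\ \geq\ b(C')-a(C')-\tfrac32\tau(C').$$
Hence
$$(C'')^2\geq(1-5\eta)\,b(C')>\left(1-\tfrac\epsilon2\right)b(C')\geq(2-\epsilon)\,r.$$

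Blowing up changes neither the fundamental group of the surface nor the normalisation of the curve. So $\Pi(X,C'')=\Pi(X',C')$, and the pair $(X,C'')$ has both required properties. ∎
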